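\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\ms}[1]{\mathscr #1}
\newcommand{\bP}{\mathbf P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\lw}{lw}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Generalized Clifford algebras and stable Ulrich bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the center and the global dimension of the Clifford algebra of
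a form of higher degree in characteristic $0$, and show that the algebra is
prime and residually finite dimensional. Our construction of its irreducible
representations also shows that every smooth complete intersection of
positive dimension, other than a linear space, a quadric or a curve of genus
$1$, carries stable Ulrich bundles of arbitrarily large rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to settle the basic structural questions about
generalized Clifford algebras and, with them, the existence problem for
stable Ulrich bundles of large rank on complete intersections.

To a form $f$ of degree $d$ in $n$ variables, Roby \cite{Roby} attached the
universal algebra $C(f)$ in which $f$ becomes the $d$th power of a linear
form. For $d=2$ this is the classical Clifford algebra, and for a
nondegenerate binary cubic, Haile \cite{Haile} proved that it is Azumaya over
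an affine elliptic curve. In general it is infinite dimensional
\cite{Revoy,Childs}, and most of what is known concerns its finite
dimensional representations. Van den Bergh \cite{VdB} identified these with
what are now called Ulrich bundles on the hypersurface $t^d=f$, and deduced
that the algebra of a nondegenerate binary form of degree at least $4$ has
irreducible representations of unbounded dimension. Coskun, Kulkarni and
Mustopa \cite{CKM} did the same for ternary cubics.

The corresponding geometric problem, taken up by Casanellas and Hartshorne
\cite{CH}, is to find \emph{stable} Ulrich bundles of high rank on a given
variety. Some varieties have no Ulrich bundles at all \cite{Anghel}, but
complete intersections always do \cite{HUB}. Stable ones of unbounded rank
have been found on curves of genus at least $2$ and on particular classes of
complete intersections, such as cubics of dimension $2$, $3$ and $4$
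\cite{CH,LMS,FK}, general K3 surfaces \cite{AFO}, and intersections of two
quadrics (see \cite{CKL,JLM}). These results rely on unobstructed deformation
theory or on a special description of the derived category. The wildness
theorem of Faenzi and Pons-Llopis \cite{FPL} is much more general, but it
concerns indecomposable arithmetically Cohen--Macaulay sheaves, obtained as
extensions, and an extension of Ulrich bundles is never stable.

We solve the problem for all smooth complete intersections. Stable Ulrich
bundles of unbounded rank $r$ exist, in families whose dimension is of order
$r^2$, except on linear spaces, quadrics and curves of genus $1$. The method
is to move representations from the Clifford algebra of one finite morphism
to that of another. If $w^d=g$ and $B^d=g-F$ for matrices $w$ and $B$ of
linear forms, then $w\otimes 1-1\otimes B$ presents an Ulrich sheaf on $F=0$.
Tensor constructions of this kind go back to \cite{Childs,HUB}. The new point
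is that, for fixed $B$, the \emph{stable factors} of this sheaf determine the
semisimplification of $w$ up to finitely many choices. Since $g$ is at our
disposal, we can import large moduli spaces from a curve or a del Pezzo
surface.

On the algebraic side, we show for $d\geq3$ and $n\geq2$ that $C(f)$ is prime
and residually finite dimensional, and that binary cubics are the only forms
for which the center can be larger than the ground field. Its global
dimension is infinite if $f$ is degenerate, and is otherwise
\[ n-\lfloor n/d\rfloor-\lceil n/d\rceil. \]
This gives $0$ for quadratic forms and $1$ for binary cubics, in agreement
with the classical results.

\subsection{Structure of the paper}
Section~\ref{sec:ulrich} contains the transfer of representations
(Proposition~\ref{transfer}) and its consequences for stable Ulrich bundles
(Theorem~\ref{main} and Corollary~\ref{ci}). In Section~\ref{sec:ring} we
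turn to the ring $C(f)$, its ideals and its center (Theorem~\ref{ring}). The
global dimension is computed in Section~\ref{sec:gldim}
(Theorem~\ref{gldim}). Appendix~\ref{sec:explicit} supplies the matrix roots
of forms and the low dimensional examples from which the constructions start.

\section{Representations and stable Ulrich bundles}\label{sec:ulrich}

\subsection{Notation}
Throughout the paper, $k$ is an algebraically closed field of characteristic
$0$, and unadorned tensor products are over $k$. In this section $m\geq1$,
\[ R=k[x_0,\dots,x_m],\qquad S=R[z_1,\dots,z_s], \]
and all variables have degree $1$. A \emph{linear matrix} over $R$ on a
vector space $H$ is an element of $\End(H)\otimes R_1$, and products of such
matrices are taken in $\End(H)\otimes R$. We use the same language over $S$.
Stability means slope stability with respect to $\ms O(1)$.

A coherent sheaf $\ms E$ on a projective scheme $X$ of dimension $m$ is
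\emph{Ulrich} if its direct image under a finite linear projection
$X\to\bP^m$ is a trivial bundle. Equivalently, $\ms E(-1),\dots,\ms E(-m)$
have no cohomology \cite{ES}. If $X$ is smooth and connected, an Ulrich sheaf
is locally free.

\subsection{The Clifford algebra of a projection}
Let $X\subset\bP^{m+s}$ be a closed subscheme of dimension $m$, defined by an
ideal $I\subset S$. Choose the coordinates so that $X$ does not meet the
linear space $x_0=\dots=x_m=0$, and let $\phi:X\to\bP^m$ be the projection.

\begin{defn}
A \emph{representation} of $X$ is a finite dimensional vector space $H$ with
commuting linear matrices $Z_1,\dots,Z_s$ over $R$ such that
$h(x,Z_1,\dots,Z_s)=0$ for all $h\in I$.
\end{defn}

These are the finite dimensional modules over the algebra generated by the
coefficients of the $Z_l$, subject to the stated relations. In the language
of \cite{KL}, they are the representations of the Clifford algebra of $\phi$.
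A representation is the same as a structure of graded $S/I$-module on the
$R$-module $H\otimes R$. Thus representations are equivalent to Ulrich
sheaves, as in \cite{VdB,KL}, and a bundle of rank $r$ corresponds to a
representation of dimension $r\deg X$.

\begin{lem}[cf.~\cite{CH}]\label{stable}
If $X$ is smooth and connected, a representation is irreducible if and only
if the associated Ulrich bundle $\ms E$ is stable.
\end{lem}
\begin{proof}
Let $\ms F\subset\ms E$ be a nonzero saturated subsheaf. The slope of
$\phi_*\ms F$ is an increasing affine function of the slope of $\ms F$. A
saturated subsheaf of $H\otimes\ms O_{\bP^m}$ has degree at most $0$. If the
degree is $0$, its Pl\"ucker coordinates are constant, so it is
$H'\otimes\ms O_{\bP^m}$ for a subspace $H'$. Hence
$\mu(\ms F)\leq\mu(\ms E)$, with equality exactly when $\ms F$ comes from a
subrepresentation.
\end{proof}

Let $\Rep_N(X)$ be the reduced affine scheme of representations on $k^N$, and
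let $M_N(X)$ be its affine quotient by $\GL_N$. The points of $M_N(X)$ are
the isomorphism classes of semisimple representations, and the quotient map
is semisimplification \cite{Artin}. Let $M_N^{\rm irr}(X)$ be the open subset
of irreducible representations. Counting matrix entries gives
\begin{equation}\label{upper}
\dim M_N(X)\leq (m+1)sN^2 .
\end{equation}

\begin{defn}
We say that $X$ has \emph{quadratic growth} if
$\limsup_N\dim M_N(X)/N^2>0$.
\end{defn}

\begin{lem}\label{irreducible}
If $X$ has quadratic growth, there is an $\epsilon>0$ such that
$\dim M_N^{\rm irr}(X)\geq\epsilon N^2$ for infinitely many $N$.
\end{lem}
\begin{proof}
Suppose that $\dim M_N(X)\geq\epsilon N^2$. The images of the direct sum maps
$\prod_iM^{\rm irr}_{N_i}(X)\to M_N(X)$, for the partitions $N=\sum N_i$,
cover $M_N(X)$. For some partition we therefore have
$\sum_i\dim M^{\rm irr}_{N_i}(X)\geq\epsilon N\sum_iN_i$, and so for some $i$
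\[ \dim M^{\rm irr}_{N_i}(X)\geq\epsilon NN_i\geq\epsilon N_i^2 . \]
By \eqref{upper}, $N_i\geq\epsilon N/((m+1)s)$, which tends to infinity with
$N$.
\end{proof}

\begin{thm}\label{main}
Let $Y\subset\bP^{m+s}$ be a closed subscheme of dimension $m+c$ which
carries a nonzero Ulrich sheaf. Let $F_1,\dots,F_c$ be forms of degrees
$d_1,\dots,d_c$ such that $X=Y\cap V(F_1,\dots,F_c)$ has dimension $m\geq1$.
Assume one of the following:
\begin{enumerate}
\item $c=1$ and $d_1\geq4$;
\item $c=1$, $d_1=3$ and $m\geq2$;
\item $c=2$, $d_1=d_2=2$ and $m\geq2$.
\end{enumerate}
Then $X$ has quadratic growth. In particular, if $X$ is smooth and connected,
there is an $\epsilon>0$ such that, for infinitely many $r$, the moduli space
of stable Ulrich bundles of rank $r$ on $X$ has dimension at least
$\epsilon r^2$.
\end{thm}

The proof is given at the end of the next subsection.

\subsection{Transfer of representations}
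Let $Y$, $F_1,\dots,F_c$ and $X$ be as in the first two sentences of
Theorem~\ref{main}, with $c$ and the degrees $d_j\geq2$ arbitrary. Choose any
forms $g_1,\dots,g_c\in R$ of degrees $d_1,\dots,d_c$, and put
\[ X'=V(t_1^{d_1}-g_1,\dots,t_c^{d_c}-g_c)\subset\bP^{m+c}. \]
A representation of $X'$ is a space $W$ with commuting linear matrices
$w_1,\dots,w_c$ over $R$ such that $w_j^{d_j}=g_j$.

\begin{prop}\label{transfer}
There is an integer $\kappa>0$ such that for every $N$ there is a morphism
with finite fibers $M_N(X')\to M_{\kappa N}(X)$.
\end{prop}

We fix two auxiliary objects. The first is the graded $S$-module $G$ of
twisted global sections of a nonzero Ulrich sheaf on $Y$. It is free, with a
basis in degree $0$, over a polynomial ring in $m+c+1$ linear forms. It
therefore has depth $m+c+1$ and Hilbert series $(\dim G_0)/(1-T)^{m+c+1}$.

The second is a nonzero finite dimensional space $U$ with commuting linear
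matrices $B_1,\dots,B_c$ over $S$ such that
\[ B_j^{d_j}=g_j-F_j . \]
To obtain it, apply Lemma~\ref{roots} to each $g_j-F_j$ and let $B_j$ act on
the $j$th factor of the tensor product of the resulting spaces. We write
\[ B_j=B_j^0+\sum_lz_lB_{jl},\qquad
B_j^0\in\End(U)\otimes R_1,\quad B_{jl}\in\End(U). \]

Given a representation $W$ of $X'$, set $L=W\otimes U\otimes G$. The matrices
\[ D_j=w_j\otimes1-1\otimes B_j \]
are commuting $S$-linear endomorphisms of $L$ of degree $1$. Let
$E=L/\sum_jD_jL$.

\begin{lem}\label{free}
The module $E$ is annihilated by the ideal of $Y$ and by the $F_j$, and the
map $L_0\otimes R\to E$ is an isomorphism. Thus $L_0=W\otimes U\otimes G_0$
is a representation $\Phi(W)$ of $X$. Its matrices $Z_l$ are regular
functions on $\Rep_N(X')$.
\end{lem}
\begin{proof}
The matrices $w_j\otimes1$ and $1\otimes B_j$ commute, and their $d_j$th
powers differ by $F_j$. So $D_j$ divides $F_j$, and $F_jE=0$.

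Let $P=R[\tau_1,\dots,\tau_c]$ act on $L$, with $\tau_j$ acting as $D_j$. The
finite $S$-module $L/(x,\tau)L$ is annihilated by the equations of $X$ and by
$x_0,\dots,x_m$, so it has finite length. Hence $L$ is finite over $P$. Now
$L$ is a graded module over the commutative ring $S[\tau]$, finite over both
$S$ and $P$, so its depths over these two rings agree. As $P$ has dimension
$m+c+1$, it follows that $L$ is free over $P$. Its Hilbert series is
$(\dim L_0)/(1-T)^{m+c+1}$, so $L=L_0\otimes P$ and $E=L_0\otimes R$.

To compute $Z_lv$ for $v\in L_0$, we apply to $z_lv$ the inverse of the
isomorphism $L_0\otimes P_1\to L_1$ and then set $\tau=0$. The entries of
this isomorphism are polynomials in the coefficients of the $w_j$. It is
invertible at every point of $\Rep_N(X')$, so its inverse is regular.
\end{proof}

We next go in the opposite direction. Let $\ms A$ be the free associative
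algebra on $c(m+1)$ generators, so that an $\ms A$-module is a vector space
with $c$ arbitrary linear matrices over $R$. For a representation
$(H,Z_1,\dots,Z_s)$ of $X$, let $\Psi(H)$ be the space $\Hom(U,H)$ with the
linear matrices
\[ \widetilde w_j(\psi)=\psi\circ B_j^0+\sum_lZ_l\circ\psi\circ B_{jl}. \]
This defines an exact functor $\Psi$ from representations of $X$ to finite
dimensional $\ms A$-modules.

\begin{lem}\label{recover}
Every representation $W$ of $X'$ is isomorphic to an $\ms A$-submodule of
$\Psi(\Phi(W))$.
\end{lem}
\begin{proof}
Fix a nonzero $e\in G_0$. For $v\in W$ define $\psi_v:U\to L_0$ by
$\psi_v(u)=v\otimes u\otimes e$. The vanishing of
$D_j(v\otimes u\otimes e)$ in $E_1=L_0\otimes R_1$ reads
\[ (w_jv)\otimes u\otimes e
 =v\otimes B_j^0u\otimes e+\sum_lZ_l(v\otimes B_{jl}u\otimes e). \]
The right side is $\widetilde w_j(\psi_v)(u)$. So the injective map
$v\mapsto\psi_v$ intertwines $w_j$ and $\widetilde w_j$.
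\end{proof}

\begin{proof}[Proof of Proposition~\ref{transfer}]
Let $\kappa=\dim U\cdot\dim G_0$. By Lemma~\ref{free}, $\Phi$ is a morphism
$\Rep_N(X')\to\Rep_{\kappa N}(X)$. It preserves isomorphism, so it induces a
morphism $M_N(X')\to M_{\kappa N}(X)$. Suppose that the semisimple
representation $W$ maps to the semisimple representation $H$. Since $\Psi$ is
exact, $\Psi(\Phi(W))$ and $\Psi(H)$ have the same composition factors. By
Lemma~\ref{recover}, every irreducible summand of $W$ is one of the finitely
many composition factors of $\Psi(H)$. For a given $H$, this leaves finitely
many $W$ of dimension $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In the three cases we take, respectively,
\begin{enumerate}
\item $g_1=x_0^{d_1}+x_1^{d_1}$;
\item $g_1=x_0^3+x_1^3+x_2^3$;
\item $g_1=x_0^2+x_1^2+x_2^2$ and $g_2=x_0^2+2x_1^2+3x_2^2$.
\end{enumerate}
In the variables which actually occur, the equations $t_j^{d_j}=g_j$ define a
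smooth variety $X''$. It is a plane curve of genus at least $3$, a cubic
surface, or a quartic del Pezzo surface, so it has quadratic growth by
Lemma~\ref{examples}. A representation of $X''$ is a representation of $X'$
whose matrices do not involve the remaining variables. This gives injective
morphisms $M_N(X'')\to M_N(X')$. By Proposition~\ref{transfer},
$\dim M_{\kappa N}(X)\geq\dim M_N(X'')$, so $X$ has quadratic growth. The
last assertion follows from Lemmas~\ref{stable} and~\ref{irreducible}.
\end{proof}

\subsection{Complete intersections}

\begin{cor}\label{ci}
A smooth complete intersection $X$ of positive dimension carries stable
Ulrich bundles of arbitrarily large rank if and only if it is not a linear
space, a quadric in its linear span, or a curve of genus $1$. When it does,
it has quadratic growth.
\end{cor}
\begin{proof}
We may assume that no equation of $X$ is linear. Suppose that $X$ is not one
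of the exceptions. If it is a curve, its genus is at least $2$, and we use
Lemma~\ref{examples}. Otherwise we single out one equation of degree at least
$3$, or else two quadrics, and let $Y$ be defined by the other equations. The
complete intersection $Y$ has a nonzero Ulrich sheaf by \cite{HUB} (or by
Lemma~\ref{free}, with $G=S$, $g_j=0$ and $W=k$). So Theorem~\ref{main}
applies.

Conversely, Ulrich bundles on a linear space are trivial. Those on a quadric
are modules over a classical Clifford algebra, which is finite dimensional.
On a curve of genus $1$ they have integral slope, and a stable bundle of
integral slope has rank $1$ \cite{Atiyah}.
\end{proof}

\begin{rem}
By \eqref{upper}, the order $r^2$ cannot be improved. The argument does not
determine which individual ranks occur.
\end{rem}

\section{The Clifford algebra of a form}\label{sec:ring}

\subsection{Notation and statement}
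From now on $R=k[x_1,\dots,x_n]$, and $f=\sum f_\alpha x^\alpha$ is a form of
degree $d\geq2$, possibly zero. Let $a_1,\dots,a_n$ be noncommuting variables
and put $a=\sum x_ia_i$. The coefficient $s_\alpha$ of $x^\alpha$ in
$a^{|\alpha|}$ is the sum of all words in which each $a_i$ occurs $\alpha_i$
times. By definition,
\[ C(f)=k\langle a_1,\dots,a_n\rangle/(s_\alpha-f_\alpha:|\alpha|=d). \]
Its finite dimensional modules are the representations of the hypersurface
$t^d=f$ in $\bP^n$.

\begin{thm}\label{ring}
Suppose that $d\geq3$ and $n\geq2$.
\begin{enumerate}
\item\label{prime} The algebra $C(f)$ is prime.
\item\label{rfd} Every nonzero element of $C(f)$ acts nontrivially on some
finite dimensional module.
\item\label{center} If $(d,n)\neq(3,2)$, the center of $C(f)$ is $k$.
\item\label{big} If $(d,n)\neq(3,2)$, then $C(f)$ has irreducible
representations of arbitrarily large finite dimension.
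\end{enumerate}
\end{thm}

Part~\eqref{big} comes from Section~\ref{sec:ulrich}. For the other parts we
need two lemmas on words.

\subsection{Reduced words}
Order the letters by $a_1<\dots<a_n$, and order words first by length and
then lexicographically. The largest word $\omega_\alpha$ of $s_\alpha$ is the
weakly decreasing one. A \emph{run} of a word is a maximal weakly decreasing
block of consecutive letters. A word is \emph{reduced} if all of its runs
have length less than $d$. Bases of $C(f)$ were already studied in
\cite{Revoy}, and we include the next lemma to have the form we need.

\begin{lem}\label{basis}
The reduced words form a basis of $C(f)$. In particular, the graded algebra
associated to the length filtration of $C(f)$ is $C(0)$.
\end{lem}
\begin{proof}
We apply the diamond lemma \cite{Bergman} to the relations
$r_\alpha=s_\alpha-f_\alpha$. Every ambiguity is a weakly decreasing word, in
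which each block of $d$ consecutive letters can be rewritten. Comparing
consecutive blocks, we see that it suffices to treat the words $\omega_\beta$
of length $d+1$. The coefficient of $x^\beta$ in $a(a^d-f)=(a^d-f)a$ is
\[ \sum_{\beta_i>0}a_ir_{\beta-e_i}=\sum_{\beta_i>0}r_{\beta-e_i}a_i, \]
where $e_i$ is the $i$th unit vector. On each side exactly one summand has
largest word $\omega_\beta$, and the others have smaller largest words. So
the ambiguity is resolvable relative to the order.
\end{proof}

For $u\neq0$, the \emph{leading word} $\lw(u)$ is the largest reduced word in
the expansion of $u$. Rewriting only lowers words. Hence, if $u$ is given as
a combination of words of which the largest is reduced, that word is
$\lw(u)$. In particular,
\begin{equation}\label{product}
uv\neq0\ \text{ and }\ \lw(uv)=\lw(u)\lw(v)\quad
\text{whenever $\lw(u)\lw(v)$ is reduced.}
\end{equation}
When $d\geq3$, this applies if $\lw(u)$ ends with $a_1a_n$ and $\lw(v)$
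begins with $a_1a_n$, because the run at the junction has length $2$.

\begin{lem}\label{ends}
Let $d\geq3$ and $n\geq2$, and let $u\in C(0)$ be nonzero and homogeneous.
There are $0\leq i,j<d$ such that $ua_n^ia_1$ is nonzero with leading word
ending in $a_1a_n$, and $a_na_1^ju$ is nonzero with leading word beginning
with $a_1a_n$.
\end{lem}
\begin{proof}
The reduced words are the words $va_n^l$ with $0\leq l<d$, where $v$ is
reduced and does not end in $a_n$. Since $a_n^d=0$, there is an $i<d$ with
$ua_n^i=u'a_n^{d-1}$, where $u'$ is a nonzero combination of such words $v$.
Then
\[ ua_n^ia_1=-u'(a_n^{d-2}a_1a_n+a_n^{d-3}a_1a_n^2+\dots+a_1a_n^{d-1}). \]
The largest word here is $\lw(u')a_n^{d-2}a_1a_n$, which is reduced.

Likewise $a_1^ju=a_1^{d-1}u''$ for some $j<d$, where $u''$ is a nonzero
combination of reduced words not beginning with $a_1$. Then
\[ a_na_1^ju=-(a_1a_na_1^{d-2}+\dots+a_1^{d-1}a_n)u'', \]
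and the largest word $a_1a_na_1^{d-2}\lw(u'')$ is reduced.
\end{proof}

\subsection{Ideals and the center}

\begin{proof}[Proof of Theorem~\ref{ring}]
For part~\eqref{prime}, Lemma~\ref{ends} and \eqref{product} show that for
nonzero homogeneous $u,v\in C(0)$ there is a word $y$ with $uyv\neq0$.
Applying this to the top degree parts of two nonzero elements of $C(f)$, we
see that $C(f)$ is prime.

For part~\eqref{rfd}, take $(U,B,\gamma)$ as in Lemma~\ref{roots} for the
form $f$. The elements $a\otimes\gamma$ and $1\otimes B$ of
$C(0)\otimes\End(U)\otimes R$ commute up to a primitive $d$th root of unity,
so the $d$th power of their sum is $0+f$. We obtain a homomorphism
\[ C(f)\to C(0)\otimes\End(U),\qquad a\mapsto a\otimes\gamma+1\otimes B. \]
If $u\in C(f)$ has top degree part $u_e\in C(0)_e$, then the degree $e$
component of its image is $u_e\otimes\gamma^e\neq0$. So $u$ acts nontrivially
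on the finite dimensional space $(C(0)/C(0)_{>e})\otimes U$.

For part~\eqref{center}, passing to top degree parts, it suffices to rule out
a nonzero central element $z\in C(0)$, homogeneous of degree $e>0$. By
part~\eqref{prime}, such a $z$ is not a zero divisor. Define words
\[
(b,b')=\begin{cases}
(a_1a_na_1,\ a_na_1a_n)&\text{if }d\geq4,\\
(a_1a_na_1a_2,\ a_2a_na_1a_n)&\text{if }d=3\text{ and }n\geq3.
\end{cases}
\]
Let $\omega$ be a reduced word. Inspection of the run at the junction shows
that $b\omega$ is reduced if $\omega$ begins with $a_n$ or with $a_1a_n$, and
that $\omega b'$ is reduced if $\omega$ ends with $a_1$ or with $a_1a_n$.

Lemma~\ref{ends}, applied to $a_nz$, gives $p_0=a_na_1^ja_n$ such that
$\lw(p_0z)$ begins with $a_1a_n$. The leading word of $p_0$ is $a_na_1^ja_n$
if $j\leq d-2$, and is $a_1a_na_1^{d-2}a_n$ if $j=d-1$. So for $p=bp_0$, both
$\lw(p)$ and $\lw(pz)$ begin with $a_1a_n$.

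In the same way, the lemma applied to $za_1$ gives $q_0=a_1a_n^ia_1$ such
that $\lw(zq_0)$ ends with $a_1a_n$. The leading word of $q_0$ is
$a_1a_n^ia_1$ if $i\leq d-2$, and is $a_1a_n^{d-2}a_1a_n$ if $i=d-1$. So for
$q=q_0b'$, both $\lw(q)$ and $\lw(zq)$ end with $a_1a_n$.

The word $y=b(a_1a_n)^e$ is reduced, and begins and ends with $a_1a_n$. From
$(zq)yp=qy(pz)$ and \eqref{product} we get an equality of words
\[ \lw(zq)\,y\,\lw(p)=\lw(q)\,y\,\lw(pz). \]
The two displayed copies of $y$ are offset by $e$ letters, so $y$ has period
$e$. But if $d\geq4$, the block $a_1a_1$ occurs in $y$ only at positions $3$
and $4$, and if $d=3$, the letter $a_2$ occurs only at position $4$. Since
$y$ has length at least $e+4$, this is a contradiction.

Finally, part~\eqref{big} follows from Theorem~\ref{main}, with $Y=\bP^n$ and
$F_1=t^d-f$, together with Lemma~\ref{irreducible}.
\end{proof}

\section{Global dimension}\label{sec:gldim}

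\subsection{Statement and a resolution}
We write $C=C(f)$, with $d\geq2$ and $n\geq1$. The form $f$ is
\emph{nondegenerate} if its partial derivatives have no common zero other
than the origin.

\begin{thm}\label{gldim}
If $f$ is nondegenerate, the global dimension of $C$ is
\[ \delta=n-\lfloor n/d\rfloor-\lceil n/d\rceil. \]
If $f$ is degenerate, the global dimension of $C$ is infinite.
\end{thm}

The proof uses a Koszul complex of the kind introduced for higher degree
relations in \cite{Berger,BG}. Define $\nu:\Z\to\Z$ by
\[ \nu(2l)=ld,\qquad\nu(2l+1)=ld+1. \]
Let $\Gamma_e=R_e^\vee$, with basis $\xi_\alpha$ dual to the monomials, and
let $R$ act on $\Gamma=\bigoplus\Gamma_e$ by contraction. On
$C\otimes\Gamma\otimes C$ consider the commuting operators
\[ \lambda(u\otimes\xi\otimes v)=\sum_iua_i\otimes x_i\xi\otimes v,\qquad
\rho(u\otimes\xi\otimes v)=\sum_iu\otimes x_i\xi\otimes a_iv. \]
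Both $\lambda^d$ and $\rho^d$ are contraction by $f$. So the bimodules
$K_i=C\otimes\Gamma_{\nu(i)}\otimes C$ form a complex, with differential
$K_i\to K_{i-1}$ equal to $\lambda-\rho$ for $i$ odd and to
$\sum_j\lambda^j\rho^{d-1-j}$ for $i$ even.

\begin{lem}\label{resolution}
The complex $K_\bullet$, augmented by multiplication $K_0\to C$, is a
resolution of $C$.
\end{lem}
\begin{proof}
Filtering by total degree and using Lemma~\ref{basis}, we may assume that
$f=0$. The augmented complex then consists of nonnegatively graded free right
$C$-modules, so it suffices to prove exactness after applying $-\otimes_Ck$.
That is, we must show that the modules $C\otimes\Gamma_{\nu(i)}$, with
differentials $\lambda$ and $\lambda^{d-1}$, resolve $k$.

We argue by leading words, as in \cite{Anick}. To the basis element
$u\otimes\xi_\alpha$, with $u$ a reduced word, attach the word
$u\omega_\alpha$. The differential does not increase the attached word. On
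the associated graded complex it moves the first $1$ or $d-1$ letters of
$\omega_\alpha$ to the end of $u$, and gives zero if the result is not
reduced. This graded complex is a direct sum over words $\omega$, and the
empty word contributes $k$.

Let $\omega$ be nonempty, with last run of length $\ell$. If an earlier run
has length at least $d$, the summand for $\omega$ is zero. Otherwise it has
one basis element for each $i\geq0$ with $\ell-d<\nu(i)\leq\ell$. There are
exactly two such $i$, they are consecutive, and the differential takes one
basis element to the other. So the summand is acyclic.
\end{proof}

\subsection{The computation}
For a $C$-bimodule $M$, let $T^\bullet(M)$ be the complex of graded free
$R$-modules with $T^i=M\otimes R(\nu(i))$ for $i\in\Z$. Its differential
$T^i\to T^{i+1}$ is
\[ \partial(u)=au-ua\quad(i\text{ even}),\qquad
\partial'(u)=\sum_{j=0}^{d-1}a^jua^{d-1-j}\quad(i\text{ odd}). \]
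By Lemma~\ref{resolution}, its degree $0$ part computes the Hochschild
cohomology $H^*(C,M)$. Recall that
$\Ext^i_C(W,W')=H^i(C,\Hom_k(W,W'))$ for any left modules $W$ and $W'$. Let
$\fm$ be the irrelevant ideal of $R$.

\begin{lem}\label{duality}
If $f$ is nondegenerate, there are isomorphisms, natural in $M$,
\[ H^i(C,M)\cong H^{i-n}\big(T^\bullet(M)\otimes_RH^n_\fm(R)\big)_0 . \]
The $j$th term of the degree $0$ complex on the right is
$M\otimes\Gamma_{-\nu(j)-n}$.
\end{lem}
\begin{proof}
Take a second set of variables $y$, and replace $a$ by $\sum y_ia_i$ wherever
it acts on the left in $\partial$ and $\partial'$. The resulting operators
compose, in either order, to $f(y)-f(x)$. Differentiating with respect to
$y_i$ and setting $y=x$ shows that multiplication by
$\partial f/\partial x_i$ on $T^\bullet$ is null-homotopic.

Let $\check C$ be the extended \v{C}ech complex of $R$ on the $n$ partial
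derivatives. It is a bounded complex whose only cohomology is $H^n_\fm(R)$,
in degree $n$. Since $T^\bullet$ becomes acyclic after inverting any partial
derivative, $T^\bullet\otimes_R\check C\to T^\bullet$ is a
quasi-isomorphism. Since the $T^i$ are free, so is
$T^\bullet\otimes_R\check C\to T^\bullet\otimes_RH^n_\fm(R)[-n]$. Finally,
$H^n_\fm(R)$ is the $R$-module $\Gamma$, with $\Gamma_e$ in degree $-n-e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gldim}]
Suppose that $f$ is nondegenerate. The largest $j$ with $\nu(j)\leq-n$ is
$j_0=-\lfloor n/d\rfloor-\lceil n/d\rceil$. By Lemma~\ref{duality},
$H^i(C,M)=0$ for all $M$ and all $i>n+j_0=\delta$. So the global dimension is
at most $\delta$.

Let $W$ and $W'$ be finite dimensional modules, on which $a$ acts by the
linear matrices $A$ and $A'$, and put $e=-\nu(j_0)-n\geq0$. By
Lemma~\ref{duality}, $\Ext_C^\delta(W,W')$ is the cokernel of the
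differential into the term of index $j_0$. Using the trace pairing, we find
that its dual is the space of $\psi\in\Hom_k(W',W)\otimes R_e$ satisfying
\[ \psi A'-A\psi=0\quad(j_0\text{ odd}),\qquad
\sum_{j=0}^{d-1}A^j\psi(A')^{d-1-j}=0\quad(j_0\text{ even}). \]
By Lemma~\ref{roots} we may choose $W\neq0$. Let $W'$ be the same space, with
$A'=A$ in the first case and $A'=\zeta A$ in the second, where $\zeta$ is a
primitive $d$th root of unity. Then $\psi=\mathrm{id}\otimes x_1^e$ is a
solution, and $\Ext^\delta_C(W,W')\neq0$.

Now suppose that the partial derivatives of $f$ vanish at a point $p\neq0$.
By Lemma~\ref{roots}, there is a finite dimensional module $W$ on which
$A(p)$ has a Jordan block of size $1$ with eigenvalue $0$. The fiber at $p$
of $T^\bullet=T^\bullet(\End_kW)$ then has a nonzero direct summand with zero
differential, so it is not exact. An exact complex of finite free modules
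over a regular local ring is split exact. Therefore the localization of
$T^\bullet$ at $p$ is not exact either. It follows that some $H^i(T^\bullet)$
is a finite graded $R$-module of infinite length, and so is nonzero in all
large degrees. Hence
\[ \Ext_C^{i+2l}(W,W)=H^{i+2l}(T^\bullet)_0=H^i(T^\bullet)_{ld}\neq0 \]
for all large $l$.
\end{proof}

\begin{cor}
If $f$ is nondegenerate and $d$ divides $n+1$, then $C$ is a Calabi--Yau
algebra of dimension $\delta=(n+1)(d-2)/d$. That is, $C$ has a finite
resolution by finitely generated projective bimodules, and
$H^i(C,C\otimes C)$ is isomorphic to the bimodule $C$ for $i=\delta$ and is
zero otherwise.
\end{cor}
\begin{proof}
The first assertion follows from Lemma~\ref{resolution} and the vanishing of
$H^i(C,-)$ for $i>\delta$. Under our hypothesis $j_0$ is odd and
$-\nu(j_0-i)-n=\nu(i)$. Take $M=C\otimes C$ in Lemma~\ref{duality} and
exchange the two factors. The complex on the right becomes $K_\bullet$, up to
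the signs of the differentials, with $K_0$ placed at index $j_0$. Now apply
Lemma~\ref{resolution}.
\end{proof}

When $d\leq n$, this number is also the Calabi--Yau dimension of the
Kuznetsov component of the hypersurface $t^d=f$ \cite{Kuz}.

\appendix

\section{Explicit representations}\label{sec:explicit}

\subsection{Matrix roots of a form}
The following construction is that of \cite{Childs,BH}, with attention paid
to a singular point. Fix a primitive $d$th root of unity $\zeta$, where
$d\geq2$. Recall that $vu=\zeta uv$ implies $(u+v)^d=u^d+v^d$.

\begin{lem}\label{roots}
For every form $f$ of degree $d$ there are a nonzero finite dimensional space
$U$, a linear matrix $B$ on $U$ and $\gamma\in\End(U)$ such that
\[ B^d=f,\qquad\gamma^d=1,\qquad\gamma B=\zeta B\gamma. \]
If the partial derivatives of $f$ vanish at $p\neq0$, we can arrange that $U$
has a one dimensional direct summand, for the action of $B(p)$ and $\gamma$,
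on which $B(p)=0$.
\end{lem}
\begin{proof}
For $f=0$, take $U=k$, $B=0$ and $\gamma=1$. For a product
$\prod_{j\in\Z/d}\ell_j$ of linear forms, take a basis $v_j$ indexed by
$\Z/d$, and put $Bv_j=\ell_jv_{j+1}$ and $\gamma v_j=\zeta^jv_j$. Given
solutions for $f$ and $f'$, the triple
\[ (U\otimes U',\ B\otimes1+\gamma\otimes B',\ \gamma\otimes\gamma') \]
is a solution for $f+f'$. Writing $f$ as a sum of monomials proves the first
assertion.

For the second, choose coordinates with $p=(1,0,\dots,0)$. Every monomial of
$f$ has at least two factors vanishing at $p$, and we take two of them to be
$\ell_{-1}$ and $\ell_0$. Then $kv_0$ is a summand of the required kind. The
tensor product of these summands is again such a summand.
\end{proof}

\subsection{Curves and del Pezzo surfaces}
The cases below are well known in substance; see \cite{VdB,CH}. We give a
uniform argument.

\begin{lem}\label{examples}
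Let $X$ be a smooth connected projective curve of genus $g\geq2$, or an
anticanonically embedded smooth del Pezzo surface of degree $3$ or $4$. Then
$X$ has quadratic growth.
\end{lem}
\begin{proof}
We use a standard consequence of the \'etale slice theorem \cite{Luna,HL}. If
$\ms E$ is a polystable sheaf with $\Ext^2(\ms E,\ms E)=0$, then the moduli
space of Gieseker semistable sheaves is, \'etale locally at $[\ms E]$,
isomorphic to the affine quotient of $\Ext^1(\ms E,\ms E)$ by $\Aut(\ms E)$
at the origin.

The Ulrich condition is open, is preserved by extensions, and passes to
stable factors by Lemma~\ref{stable}. So it defines an open subset of the
moduli space, which is the image of $M_N(X)$ for the appropriate $N$. Pairs
of $l\times l$ matrices up to conjugation have $l^2+1$ moduli. It therefore
suffices to find, for each $l$, an Ulrich bundle $\ms E$ as above, of rank at
most $2l$, whose local model dominates the moduli space of such pairs.

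If $X$ is a curve, choose a line bundle $\ms L$ of degree $g-1$ with no
sections, and let $\ms E=\ms L(1)^{\oplus l}$. The local model is the space
of $g$-tuples of $l\times l$ matrices up to conjugation, and $g\geq2$.

If $X$ is a del Pezzo surface, let $\alpha$ be the difference of two disjoint
lines, so that $\alpha^2=-2$ and $\alpha\cdot K_X=0$. For $j\neq0$ the bundle
$\ms O(j\alpha)$ has $h^0=h^2=0$, and hence $h^1=j^2-1$ by Riemann--Roch. So
$\ms O(\pm\alpha)$ has no cohomology, and by Serre duality neither does
$\ms O(\pm\alpha+K_X)$. Thus $\ms L_\pm=\ms O(\pm\alpha-K_X)$ are Ulrich line
bundles. For $\ms E=\ms L_+^{\oplus l}\oplus\ms L_-^{\oplus l}$ we have
$\Ext^2(\ms E,\ms E)=0$. The local model is the quotient by
$\GL_l\times\GL_l$ of the space of three maps $u_1,u_2,u_3$ from one copy of
$k^l$ to another and three maps $v_1,v_2,v_3$ back. The assignment
$(u,v)\mapsto(v_1u_1,v_2u_1)$ gives the required dominant morphism.
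\end{proof}

\end{document}
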